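# The Adams differentials on the Kervaire classes have unbounded length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the cohomology of the mod 2 Steenrod algebra in internal degrees near $2^j$, in all filtrations up to about $j/2$. It follows that $h_j^2$ survives to roughly the $E_{j/2}$-page of the Adams spectral sequence. This disproves the Uniform Doomsday Conjecture of Burklund and Xu. We also prove that $Sq^0$ is eventually an isomorphism in each filtration, and that only finitely many $Sq^0$-families have internal degrees with a given odd part.

## 1. Introduction

Write $\mathrm{Ext}^{s,t}=\mathrm{Ext}^{s,t}_{\mathcal A}(\mathbb F_2,\mathbb F_2)$ for the $E_2$-page of the mod 2 Adams spectral sequence of the sphere.

### Previous results

Blanc and Ghosh [BG] showed that $d_r$ is determined by the $(r-1)$-truncated mapping algebra, that is, by cohomology operations of order at most $r$. One would like to know what order the important differentials actually require. For the Hopf invariant problem, order two suffices in all dimensions: $d_2(h_j)=h_0h_{j-1}^2\ne0$ for $j\ge4$ [A].

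For the Kervaire classes $h_j^2$ the following is known.

- The class $h_j^2$ is a permanent cycle for $j\le6$. The last case is due to Lin, Wang and Xu [LWX].
- For $j\ge7$ it supports a nonzero differential, by Hill, Hopkins and Ravenel [HHR]. The length $r(j)$ of this differential is unknown.
- The best general lower bound I know of is $r(j)\ge5$, due to Burklund and Xu [BX].

A *nontrivial $Sq^0$-family* is a sequence of nonzero classes with $a_{j+1}=Sq^0a_j$. The *Uniform Doomsday Conjecture* [BX, Conjecture 1.22] asserts that for every such family there are a fixed $r$, a fixed class $c$ and a family $b_j$ with $d_r(a_j)=cb_j\neq0$ for $j\gg0$. In particular, it predicts that $r(j)$ is eventually constant. May [M] has recently proposed an inductive approach to the Kervaire problem in which $r(j)$ would be constant.

On the algebraic side, $\mathrm{Ext}^{s,*}$ is completely known for $s\le5$ [L, C]. Palmieri [P] asked whether $(Sq^0)^{-1}\mathrm{Ext}$ is finite-dimensional in each bidegree. He also recorded Hưng's question of whether the $Sq^0$-nilpotence height is bounded in each filtration.

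### New results

**Theorem A.** *Let $s\ge0$, $j\ge 2s+1$ and $|c|<2^{j-2s-1}$. Then*
$$\mathrm{Ext}^{s-1,c}\oplus\mathrm{Ext}^{s-2,c}\longrightarrow\mathrm{Ext}^{s,2^j+c},\qquad (x,y)\mapsto h_jx+h_{j-1}^2y,$$
*is an isomorphism.*

**Corollary B.** *If $r\geq 2$ and $j>2r+4+\log_2(r-1)$, then $h_j^2$ survives to $E_{r+1}$. Hence*
$$r(j)>\tfrac12(j-\log_2j)-2,$$
*and the Uniform Doomsday Conjecture is false.*

*Proof.* For $2\le i\le r$, the differential $d_i(h_j^2)$ lies in a subquotient of $\mathrm{Ext}^{i+2,\,2^{j+1}+i-1}$. By Theorem A this group is $\mathrm{Ext}^{i+1,i-1}\oplus\mathrm{Ext}^{i,i-1}=0$. ∎

Thus the page that [BG] obtain from any fixed truncation still contains $h_j^2$ for all large $j$.

Theorem A follows from two general results.

**Theorem C.** *Let $j\ge2s+1$, and let $u$ be a positive multiple of $2^j$.*

1. *$Sq^0:\mathrm{Ext}^{s,u}\to\mathrm{Ext}^{s,2u}$ is an isomorphism.*
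2. *For $|c|<2^{j-2s-1}$, multiplication $\bigoplus_a\mathrm{Ext}^{s-a,c}\otimes\mathrm{Ext}^{a,u}\to\mathrm{Ext}^{s,u+c}$ is an isomorphism.*

Part 1 answers the two questions from [P] affirmatively. For odd $w>0$, put
$$\mathcal H^s_w=\operatorname{colim}_j\mathrm{Ext}^{s,2^jw},$$
with the colimit taken along $Sq^0$. By Theorem C it equals $\mathrm{Ext}^{s,2^jw}$ for $j\ge2s+1$.

**Theorem D.** *We have $\mathcal H_1^s=0$ for $s\ge3$. For every odd $w>0$, we have $\mathcal H^s_w=0$ for all sufficiently large $s$.*

In filtrations at most 2, $\mathrm{Ext}^{*,2^j}$ has basis $h_j,h_{j-1}^2$ [A]. So Theorems C and D imply Theorem A.

**Corollary E.** *For every odd $w$ with $\mathcal H_w^*\ne0$, some $Sq^0$-family in internal degrees $2^jw$ violates the Uniform Doomsday Conjecture.*

*Proof.* Let $s$ be maximal with $\mathcal H_w^s\ne0$. For fixed $r$ and large $j$, the target of $d_r$ on $\mathrm{Ext}^{s,2^jw}$ is a subquotient of $\bigoplus_a\mathrm{Ext}^{s+r-a,r-1}\otimes\mathcal H^a_w$. The first factor vanishes for $a\le s$, and the second for $a>s$. ∎

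This applies to every $w=2^i+1$ with $i\geq2$, since $h_jh_{j+i}\ne0$. We give no upper bound for $r(j)$. We also do not address Minami's New Doomsday Conjecture, which requires no uniformity.

### Method

Theorem C follows from descent along Frobenius (§3). For Theorem D, we realize the group scheme dual to $\mathcal A(n-1)$, extended by $\mathbb G_m$, as the generic stabilizer in a vector space of Frobenius-semilinear maps (§4). Certain equivariant sheaves on this space are acyclic (§5). Removing the non-generic strata gives a recursion that forces vanishing (§6).

The geometry is a semilinear version of feedback and controllability in linear systems theory. The vanishing theorem is analogous to Betley's for $GL_n(\mathbb F_p)$ [B]. Comparing a quotient stack with an open substack through weights on local cohomology is an idea used by Teleman [T].

## 2. Conventions and standard facts

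We work over $k=\overline{\mathbb F}_2$. Modules over group schemes are rational, and $V^{(i)}$ is the $i$-th Frobenius twist.

Let $G=\operatorname{Spec}k[\xi_0^{\pm1},\xi_1,\xi_2,\dots]$ be the group of power series $\sum\xi_ix^{2^i}$ under composition. It acts on $Q=\bigoplus_{i\ge0}kq_i$ by
$$g\,q_i=\sum_{a\le i}\xi_{i-a}^{2^a}\,q_a.$$
Put
$$L=kq_0,\qquad V_n=\langle q_0,\dots,q_n\rangle,\qquad W_n=V_n/L,\qquad\theta_n=L^{-2^{n+1}}.$$
*Weights* refer to the torus $\mathbb G_m=\{\xi_0x\}$, so $q_i$ has weight $2^i$. In any $G$-module, the weight spaces of weight at most $a$ span a submodule.

Let $A_n\subset G$ be the subgroup scheme defined by $\xi_i^{2^{n+1-i}}=0$ for $1\le i\le n$ and $\xi_i=0$ for $i>n$. Milnor's description of the dual Steenrod algebra gives
$$H^s(G,L^{-t})=\mathrm{Ext}^{s,t}\otimes k,\qquad H^s(A_n,L^{-t})=\mathrm{Ext}^{s,t}_{\mathcal A(n-1)}(\mathbb F_2,\mathbb F_2)\otimes k.$$
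A module over $G$ or $A_n$ with only positive weights has no cohomology. The generators of the May $E_1$-term for $\mathcal A(n-1)$ have internal degree less than $2^n$, so
$$H^s(A_n,L^{-t})=0\quad\text{for }t>s2^n.\tag{2.1}$$

Let $\Phi$ be pullback along the Frobenius map $G\to G$, $\xi_i\mapsto\xi_i^2$. It induces $Sq^0$ on cohomology (see [P, §1]). We have $\Phi L=L^2$ and $\Phi Q=Q^{(1)}\cong Q/L$.

A *functor of degree $d$* means a homogeneous strict polynomial functor of degree $d$ with finite-dimensional values [FS]. We extend functors to all vector spaces by filtered colimits. We use the following facts.

**(F1)** Functors have finite length. The simple ones of degree $d$ are indexed by their highest weights, the partitions of $d$. If all parts are even, the simple functor is a Frobenius twist. Every functor of degree $d$ has a right resolution by summands of sums of functors $S^d(-\otimes U)$ [FS, §§2–3].

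**(F2)** If $\dim W\ge d$, evaluation at $W$ identifies Ext between functors of degree $d$ with $\mathrm{Ext}_{GL(W)}$ [FS, Corollary 3.13].

**(F3)** For a finite-dimensional space $I$ there is a natural isomorphism
$$\mathrm{Ext}^*\big(P,\;P'(I\oplus-)_a\big)\cong\mathrm{Ext}^*\big(\Gamma^a\mathrm{Hom}(I,-)\otimes P,\;P'\big).$$
Here $\Gamma^a$ is the divided power and the subscript denotes degree $a$ in $I$. The map is induced by $(f,1):I\oplus W\to W$ for $f\in\mathrm{Hom}(I,W)$. This is the sum–diagonal adjunction [FFSS, §1] combined with [FS, Theorem 2.10].

**(F4)** A finite-dimensional $GL_m$-module has cohomology in only finitely many degrees [J, II.4].

We also use that, for $V'\subset V$, the module $P(V)$ has a natural filtration with associated graded $P(V'\oplus V/V')$. The cohomology of a semidirect product $F\rtimes\Lambda$ is the $\Lambda$-hypercohomology of the cobar complex of $F$.

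## 3. Frobenius descent and Theorem C

Let $G_1$ be the Frobenius kernel of $G$. Define $\Psi^nM$ by $\Phi\Psi^nM=H^n(G_1,M)$. For a bounded complex $C$ of $G$-modules, the Hochschild–Serre spectral sequence reads
$$H^{s-n}(G,\Psi^nM\otimes C)\Longrightarrow H^s(G,M\otimes\Phi C).\tag{3.1}$$

**Lemma 3.1.** *Let $P$ be simple of degree $d\ge0$, and let $e\in\mathbb Z$. Then $\Psi^n(P(Q)\otimes L^e)$ has a finite filtration with quotients $P'(Q)\otimes L^{e'}$. Writing $d'=\deg P'$ and $r=d+n-d'$, these satisfy:*

1. *$r\ge0$, and $r\ge1$ if $n=0<d$;*
2. *$2e'\le e+r$;*
3. *$2(d'+e')\ge d+e$.*

*Proof.* Put $W=Q/L=\Phi Q$. Then $G_1=E\rtimes\mu_2$, where $E$ is the Frobenius kernel of $\mathrm{Hom}(W,L)\subset\mathrm{Aut}(Q)$. The Hopf algebra $k[E]$ is exterior on the primitives $W\otimes L^{-1}$. So $H^*(E,M)$ is computed by the Koszul complex $M\otimes S^*(W\otimes L^{-1})$. This is compatible with the action of $G$, because the projection from the cobar complex to the Koszul complex is equivariant.

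Suppose first that $P(Q)=P_1(Q^{(1)})=\Phi P_1(Q)$ is a Frobenius twist. Then $\Psi^n(P(Q)\otimes L^e)$ is
$$P_1(Q)\otimes S^n(Q)\otimes L^{(e-n)/2}$$
if $e-n$ is even, and is zero otherwise. Here $r=d/2$, and 1–3 hold.

Otherwise, write $P(L\oplus W)=\bigoplus_iP_i(W)\otimes L^{d-i}$. The Koszul differential maps $P_i\otimes S^n$ to $P_{i-1}\otimes S^{n+1}$. So the Koszul complex is a direct sum, over $d'=i+n$, of complexes of functors of degree $d'$ evaluated at $W$. The increasing filtration by $d'$ is $G$-stable. Taking cohomology and then $\mu_2$-invariants gives the required filtration, with $r=d-i\geq 0$ and $2e'=e+d-d'$. This proves 2 and 3.

It remains to show that the differential $P=P_d\to P_{d-1}\otimes S^1$ is injective. Since $P$ is simple, it suffices to show that it is nonzero. The highest weight $\mu$ of $P$ has an odd part $\mu_i$. Let $v\in P(W)\subset P(L\oplus W)$ be a vector of weight $\mu$, and give $L$ the index $0$. The matrix units satisfy $E_{i0}v=0$, so $E_{i0}E_{0i}v=\mu_iv\ne0$. Hence $E_{0i}v\ne0$, as required. ∎

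Put $\lg e=\log_2\max(e,1)$. Property 2 implies
$$\lg e'\le\lg e+\max(r-1,0).\tag{3.2}$$

**Lemma 3.2.** *Let $P$ have degree $d$, and suppose $d+e\ge1$ and $2^j\mid u$. Then*
$$H^s(G,P(Q)\otimes L^{e-u})=0\qquad\text{if }j>d+2s+\lg e.$$

*Proof.* We may assume that $s\ge0$ and that $P$ is simple. Induct on $j$; the case $j=0$ is vacuous. Apply (3.1) with $C=L^{-u/2}$.

The quotients in Lemma 3.1 satisfy $d'+e'\ge1$ by property 3. It therefore suffices to check that
$$d'+2(s-n)+\lg e'\le d+2s+\lg e-1.$$
The left side equals $d+2s-n-r+\lg e'$. If $r\ge1$ or $n\ge1$, the inequality follows from (3.2). If $r=n=0$, then $d=0$ and $e=2e'\ge2$, so it holds again. ∎

*Proof of Theorem C.* Let $u_0$ be a positive multiple of $2^{2s+1}$. Regard $B=H^*(G,L^{-u_0})$ as a complex of trivial modules. Let $C$ be the cone of the evaluation map $B\to L^{-u_0}$ in the derived category. Thus $H^*(G,C)=0$.

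We claim that, for $P$ of degree $d$,
$$H^a(G,P(Q)\otimes L^e\otimes\Phi^iC)=0\quad\text{if }d+e>-2^i\text{ and }2d+2a+\lg e<2s+1.\tag{3.3}$$
For $i>0$, reduce to $P$ simple and apply (3.1). By property 3 and (3.2), the hypotheses pass to $(d',e',a-n,i-1)$. So we may assume $i=0$, and then $d+e\ge0$.

If $d+e\ge1$, then $P(Q)\otimes L^e\otimes B$ has positive weights, and the claim follows from Lemma 3.2.

If $d+e=0$, filter $P(Q)\otimes L^{-d}$ with quotients $P_m(Q^{(1)})\otimes L^{-m}$ for $0\le m\le d$. The quotient with $m=0$ is a trivial module, and $H^*(G,C)=0$. The others have positive weights. Lemma 3.2 applies to them with degree $2m\le2d$ and exponent $-m$. This proves (3.3).

Take $d=0$ and $e=-c$, with $0\le c<2^i$. Then (3.3) shows that $x\otimes y\mapsto x\cdot(Sq^0)^iy$ is an isomorphism
$$\mathrm{Ext}^{*,c}\otimes\mathrm{Ext}^{*,u_0}\to\mathrm{Ext}^{*,\,c+2^iu_0}$$
in filtrations at most $s$. The case $c=0$ gives part 1. Taking $i=j-2s-1$ and $u=2^iu_0$ then gives part 2 for $c\ge0$. For $c<0$ the source is zero, and the target is zero by Lemma 3.2 with $d=0$. ∎

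## 4. A space of semilinear maps

Fix $N$. Put $V=V_N$ and $W=W_N$, and let $\alpha:V\to W$ be the projection. We use the splitting $V=L\oplus W$ given by the basis. The stabilizer of $L$ in $GL(V)$,
$$\Gamma=\mathrm{Hom}(W,L)\rtimes(\mathbb G_m\times GL(W)),$$
acts on the vector space
$$X=\mathrm{Hom}(V^{(1)},W).$$
We regard $\beta\in X$ as a semilinear map and put $b=\beta(q_0)$ and $\varphi=\beta|_W$.

### A cocycle with values in $G$

The equation $\alpha(v)=\beta(v)$ defines a formal subgroup $\mathcal E_\beta$ of $V$. It is parametrized by the $L$-coordinate $x$:
$$v=xq_0+\sum_{i\ge0}x^{2^{i+1}}\varphi^ib.$$
An element $g\in\Gamma$ maps $\mathcal E_\beta$ to $\mathcal E_{g\beta}$. In the coordinate $x$, this map is a series $\kappa(g,\beta)\in G$, and
$$\kappa(g'g,\beta)=\kappa(g',g\beta)\,\kappa(g,\beta).$$
The cocycle $\kappa$ is trivial on $GL(W)$ and is the inclusion on $\mathbb G_m$. For $\gamma\in\mathrm{Hom}(W,L)$ it is
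$$\kappa(\gamma,\beta)=x+\sum_i\gamma(\varphi^ib)\,x^{2^{i+1}}.$$
Through $\kappa$, every $G$-module $Z$ gives a $\Gamma$-equivariant bundle $\mathcal O_X\otimes Z$.

### The strata

Let $X_n\subset X$ be the open set where $b,\varphi b,\dots,\varphi^{n-1}b$ are linearly independent. Thus $X=X_0\supset\dots\supset X_N$.

On $X_n$, for $i\le n$, let $\mathcal V_i$ be the preimage under $\alpha$ of the span of the first $i$ of these vectors. Then $\mathcal V_0=L$ and $\mathcal V_{i+1}=\alpha^{-1}\beta(\mathcal V_i^{(1)})$. So the sets $X_n$ and the bundles $\mathcal V_i$ are $\Gamma$-equivariant, and $\mathcal V_i/\mathcal V_{i-1}\cong L^{2^i}$.

Define $\beta_n:V_n^{(1)}\to W_n$ by $q_i\mapsto q_{i+1}$ for $i<n$ and $q_n\mapsto0$.

**Lemma 4.1.**

*(a) $X_N\cong\Gamma/A_N$, where $\kappa(-,\beta_N)$ identifies the stabilizer of $\beta_N$ with $A_N$.*

*(b) Let $n<N$, $m=N-n$ and $T=V/V_n$. Then $S_n=X_n\setminus X_{n+1}$ is smooth of codimension $m$. It is isomorphic to $\Gamma\times^HY$, where*
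$$H=\mathrm{Hom}(T,V_n)\rtimes(A_n\times GL(T)),$$
$$Y=\left\{\begin{pmatrix}\beta_n&\chi\\0&\psi\end{pmatrix}\ :\ \chi\in\mathrm{Hom}(T^{(1)},W_n),\ \psi\in\mathrm{Hom}(T^{(1)},T)\right\}.$$
*Its normal bundle is associated with $T\otimes\theta_n$. On $H\times Y$, the cocycle $\kappa$ is the projection to $A_n$.*

*Proof.* (a) For a matrix $g=(g_{ai})$ in $\Gamma$, the equation $g\beta_N=\beta_N$ says that $g_{a+1,i+1}=g_{ai}^2$ for $a,i<N$, and $g_{aN}^2=0$ for $a<N$. With $\xi_i=g_{0i}$, these are exactly the equations for $A_N$ acting on $V_N$. Since $\mathcal E_{\beta_N}=\{\sum_{i\le N} x^{2^i}q_i\}$, we get $\kappa(g,\beta_N)=\sum\xi_ix^{2^i}$.

Given a $k$-point $\beta$ of $X_N$, use $GL(W)$ to arrange that $\beta(q_i)=q_{i+1}$ for $i<N$. Put $v_i=\sum_a\xi_{i-a}^{2^a}q_a$ with $\xi_0=1$. Then $\beta(v_i)=\alpha(v_{i+1})$ for $i<N$. Since $k$ is perfect, the $\xi_i$ can be chosen so that $\beta(v_N)=0$. So $\Gamma$ acts transitively on the smooth variety $X_N$.

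(b) On $X_n$, the map $\beta$ induces
$$\sigma:(\mathcal V_n/\mathcal V_{n-1})^{(1)}\to V/\mathcal V_n,$$
whose zero locus is $S_n$. Every point of $X_n$ is $GL(W)$-conjugate to a point of the affine subspace on which $\beta(q_i)=q_{i+1}$ for $i<n$. On that subspace, $\sigma$ consists of $m$ of the coordinates. Hence $\sigma$ is transverse to zero. This gives smoothness and the normal bundle.

The map $\beta\mapsto(\mathcal V_n,\beta|_{\mathcal V_n})$ sends $S_n$ to the smooth variety of pairs $(V',\beta')$, where $V'\supset L$ has dimension $n+1$ and $\beta'$ lies in the open orbit for $V'$. By (a), this variety is $\Gamma/H$. The fibre over the base point is $Y$. Finally, $\mathcal E_\beta=\mathcal E_{\beta_n}\subset V_n$ for $\beta\in Y$, which identifies $\kappa$. ∎

## 5. Acyclicity on the whole space

Let $I$ and $J$ be finite-dimensional spaces. Let $\mathcal M(I,J)$ be the affine space of triples
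$$\varphi:W^{(1)}\to W,\qquad f:I\to W,\qquad g:W\to J.$$
The composites $g\varphi^if$, called Markov parameters, define a $GL(W)$-invariant map
$$\mathcal M(I,J)\to\prod_{i\ge0}\mathrm{Hom}(I^{(i)},J).$$
Grade functions by the action of the scalars of $GL(I)$, so that the coordinates of $f$ have $I$-degree 1.

**Lemma 5.1.** *In $I$-degree $a\le N/2$, this map identifies $k[\prod_i\mathrm{Hom}(I^{(i)},J)]$ with $k[\mathcal M(I,J)]^{GL(W)}$. In these degrees the higher $GL(W)$-cohomology of $k[\mathcal M(I,J)]$ vanishes.*

*Proof.* Scalars in $GL(W)$ act with weight $1$ on the coordinates of $\varphi$ and $g$, and with weight $-1$ on those of $f$. So only summands with $\deg_\varphi+\deg_g=a$ contribute. This settles the case $a=0$.

Consider the bifunctor
$$B(W',W'')=k\big[\mathrm{Hom}(W''^{(1)},W')\times\mathrm{Hom}(W'',J)\big],$$
contravariant in $W'$ and covariant in $W''$. Substituting $(f,1):I\oplus W\to W$ gives a map
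$$B(W,I\oplus W)_a\to S^a(\mathrm{Hom}(I,W)^*)\otimes B(W,W)=k[\mathcal M(I,J)]_a.$$
We claim it is an isomorphism on $GL(W)$-cohomology. Both sides are exact in $B$, and the homogeneous summands of $B$ that contribute have covariant degree at most $2a\le N$. Their composition factors have the form $P(W')^*\otimes P'(W'')$. For these, the claim is (F2) and (F3).

Now
$$B(W,I\oplus W)=k[\mathcal M(I^{(1)},J)]\otimes k[\mathrm{Hom}(I,J)],$$
and our map is pullback along $(\varphi,f,g)\mapsto((\varphi,\varphi f,g),\,gf)$. Only $I^{(1)}$-degrees at most $a/2$ occur. Induction on $a$ finishes the proof. ∎

For $D\ge1$, let $Z=Z_D$ be the part of $k[G/\mathbb G_m]$ of weight at most $D$. This is the dual Steenrod algebra in degrees at most $D$. By Shapiro's lemma, $L^{-t}\otimes k[G/\mathbb G_m]$ has no cohomology for $t\neq0$. Its quotient by $L^{-t}\otimes Z$ has positive weights when $t\le D$. Hence
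$$H^*(G,L^{-t}\otimes Z)=0\qquad\text{for }1\le t\le D.\tag{5.1}$$

**Proposition 5.2.** *Let $P$ have degree $d$. Suppose $t\ge0$, $1\le d+t\le D$ and $N\ge4D$. Then*
$$H^*\big(\Gamma,\;k[X]\otimes P(W^*)\otimes L^{-t}\otimes Z\big)=0.$$

*Proof.* By (F1), we may take $P=S^d(-\otimes U)$. Then $k[X]\otimes P(W^*)$ is the part of $U$-degree $d$ in $k[X']$, where $X'=X\times\mathrm{Hom}(U,W)$.

For $(\beta,f)\in X'$, the equation $\alpha(v)=\beta(v)+f(z)$ defines a formal subgroup of $V\times U$ with coordinates $(x,z)$. As in §4, we obtain a cocycle $\kappa'$ for the action of $F=\mathrm{Hom}(W,L)$ on $X'$. It takes values in the group $\mathfrak G$ of substitutions
$$(x,z)\mapsto\Big(x+\sum_{i\ge1}\xi_ix^{2^i}+\sum_{i\ge0}\eta_i(z^{(i)}),\ z\Big),\qquad\eta_i\in\mathrm{Hom}(U^{(i)},L).$$
At $\gamma\in F$ it is given by $\xi_{i+1}=\gamma\varphi^ib$ and $\eta_i=\gamma\varphi^if$. It induces a $\mathbb G_m\times GL(W)$-equivariant map of cobar complexes, which in degree $p$ is
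$$k[\mathfrak G^p]\otimes L^{-t}\otimes Z\to k[X'\times F^p]\otimes L^{-t}\otimes Z.\tag{5.2}$$

Use partial sums as coordinates on $F^p$, and partial products as coordinates on $\mathfrak G^p$. By the cocycle identity, $X'\times F^p\to\mathfrak G^p$ becomes
$$(\beta,f,\gamma_1,\dots,\gamma_p)\mapsto\big(\kappa'(\gamma_i;\beta,f)\big)_i.$$
This is the map of Lemma 5.1 for $I=L^{(1)}\oplus U$ and $J=L^{\oplus p}$.

Consider the part of (5.2) of $\mathbb G_m$-weight $0$ and $U$-degree $d$. The $I$-degree is $\deg_b+d$. On either side, a summand can have $GL(W)$-cohomology only if $\deg_\gamma\le\deg_b+d$. Since $Z$ has nonnegative weights, weight zero forces $2\deg_b-\deg_\gamma\le t$. So the $I$-degree is at most $2d+t\le N/2$.

By Lemma 5.1, the cohomology in the proposition is therefore the $U$-degree $d$ part of
$$H^*(\mathfrak G\rtimes\mathbb G_m,\;L^{-t}\otimes Z).$$
Write $\mathfrak G\rtimes\mathbb G_m=\mathfrak N\rtimes G$, where $\mathfrak N$ has coordinates $\eta_i$. The coordinates of $\eta_i$ have weight $-1$ and $U$-degree $2^i$. So in $U$-degree $d$, the $G$-module $k[\mathfrak N^p]\otimes L^{-t}$ is filtered by characters $L^{-t'}$ with $1\le t'\le d+t$. The result follows from (5.1). ∎

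### Extending powers of $\theta_N$ over $X$

For $w\in\mathbb Z$ we define an equivariant sheaf $\mathcal L_w$ on $X$.

For $w\ge0$, let $X^+\subset X\times V^{(1)}$ be the scheme of pairs $(\beta,y)$ with $\beta y=0$. Let $\mathcal L_w$ be the part of $k[X^+]$ of degree $w$ in $y$. The $N$ equations cut out a subscheme of codimension $N$. So $\mathcal L_w$ has a Koszul resolution with terms
$$\mathcal O_X\otimes\Lambda^iW^*\otimes S^{w-i}(V^{*(1)}),\qquad0\le i\le w.\tag{5.3}$$

For $w<0$, put $\mathcal L_w=\mathcal O_X\otimes(\det W\otimes(\det V)^{-2})^{w}$.

The kernel of $\beta_N$ is $L^{2^{N+1}}$. In both cases, therefore, the fibre of $\mathcal L_w$ at $\beta_N$ is $\theta_N^w$. For $P$ of degree $d$ and $t\ge0$, put
$$\mathcal F=\mathcal L_w\otimes P(W^*)\otimes L^{-t}\otimes Z.$$

**Corollary 5.3.** *If $(w,d,t)\ne(0,0,0)$, $D\ge2|w|+d+t$ and $N\ge4D$, then $H^*_\Gamma(X,\mathcal F)=0$.*

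*Proof.* For $w\ge0$, use (5.3) and filter $V^{*(1)}$ by $W^{*(1)}$ and $L^{-2}$. Proposition 5.2 applies to every resulting term.

For $w<0$, the scalar matrices in $\Gamma$ act on the sections of $\mathcal F$ with weights at least $|w|(N+2)-d-t>0$. They form a central torus, so the cohomology vanishes. ∎

## 6. Removing the strata

An $A_n$-module *of type* $(w,d,t)$ is a module
$$\theta_n^w\otimes P(W_n^*)\otimes L^{-t},\qquad w\in\mathbb Z,\quad\deg P=d,\quad t\ge0.$$
Call $(s;w,d,t)$ *null* if the following holds. For all sufficiently large $D$, and all $n$ sufficiently large in terms of $D$, we have $H^s(A_n,M\otimes Z_D)=0$ for every $M$ of this type. This is automatic for $s<0$.

**Proposition 6.1.** *For each $(w,d,t)\ne(0,0,0)$ there is a finite list of tuples $(\varepsilon;w',d',t')$, with $\varepsilon\ge0$, such that:*

1. *For every $s$, if $(s-\varepsilon;w',d',t')$ is null for all tuples in the list, then $(s;w,d,t)$ is null.*
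2. *If $w\ge0$, then $w'\ge1$, and moreover $w'>w$ whenever $\varepsilon=0$.*
3. *If $w<0$, then $w'>w$.*

*Proof.* By Lemma 4.1(a), the group whose vanishing we want is $H^s_\Gamma(X_N,\mathcal F)$. We have $H^s_\Gamma(X_0,\mathcal F)=0$ by Corollary 5.3, and there are exact sequences
$$H^s_\Gamma(X_n,\mathcal F)\to H^s_\Gamma(X_{n+1},\mathcal F)\to H^{s+1}_{\Gamma,S_n}(X_n,\mathcal F).$$
So it suffices that the last group vanish for each $n<N$. Fix $n$, and use the notation of Lemma 4.1(b).

*Step 1: restriction to the stratum.* Let $w\ge0$, and write $y=(y_0,\dots,y_n,y_T)$. Over $Y$, the equation $\beta y=0$ expresses $y_0,\dots,y_{n-1}$ in terms of $\chi y_T$ and imposes $\psi y_T=0$. The latter $m$ equations have codimension $m$. So (5.3) remains a resolution after restriction to $S_n$. That is, $\mathcal F$ and $\mathcal O_{S_n}$ are Tor-independent. Moreover, $\mathcal L_w(Y)$ is the part of $y$-degree $w$ in
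$$k[\chi]\otimes k[y_n]\otimes B,\qquad B=k[\psi,y_T]/(\psi y_T).$$
The coordinate $y_n$ spans $\theta_n$ as an $A_n$-module.

For $w<0$ the sheaf $\mathcal F$ is locally free, and
$$\mathcal L_w(Y)=k[\chi]\otimes k[\psi]\otimes\theta_n^w\otimes(\det T)^{-w}.$$

*Step 2: local cohomology.* Let $\mathcal N$ be the normal bundle of $S_n$. The local cohomology of $\mathcal O_{X_n}$ along $S_n$ is concentrated in degree $m$. Its filtration by pole order has quotients
$$\mathcal N_\nu=\det\mathcal N\otimes(S^{\nu-m}\mathcal N^*)^*,\qquad\nu\ge m.$$
Each $\mathcal N_\nu$ is $\theta_n^\nu$ tensored with a $GL(T)$-module of degree $\nu$. By Tor-independence, it suffices to prove
$$H^{s+1-m}\big(H,\ \mathcal L_w(Y)\otimes P(W^*)\otimes L^{-t}\otimes\mathcal N_\nu\otimes Z\big)=0\quad\text{for all }\nu\ge m.\tag{6.1}$$

Call the weight for the scalars in $GL(T)$ the *$T$-degree*. The coordinates of $\psi$, $\chi$ and $y_T$ have $T$-degrees $1$, $2$ and $-2$. Functions on $\mathrm{Hom}(T,V_n)$ have nonnegative $T$-degrees. Hence an $H$-module with only positive $T$-degrees has no cohomology.

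In (6.1), negative $T$-degree comes only from $P(W^*)$ and $y_T$. Together they contribute at least $-\delta$, where $\delta=d+2\max(w,0)$. So only the cases $m\le\nu\le\delta$ matter. In particular, we may assume $n\ge N-\delta$.

*Step 3: eliminating $\chi$.* An element $\gamma\in\mathrm{Hom}(T,V_n)$ fixes $\psi$ and $y_T$. It changes $y_n$ by a linear function of $y_T$, and it acts on $\chi$ by
$$\chi\mapsto\chi+\alpha\gamma\psi-\beta_n\gamma^{(1)}.$$
Filter $\mathcal L_w(Y)$ by powers of the $H$-stable ideal $(\psi,y_T)$, or of $(\psi)$ if $w<0$. High powers give modules of positive $T$-degree in (6.1), so we may pass to the associated graded.

There $\gamma$ acts on $\mathcal L_w(Y)$ only by translating $\chi$ by $-\beta_n\gamma^{(1)}$. The homomorphism
$$\mathrm{Hom}(T,V_n)\to\mathrm{Hom}(T^{(1)},W_n),\qquad\gamma\mapsto\beta_n\gamma^{(1)},$$
is faithfully flat. Let $K$ be its scheme-theoretic kernel. By Shapiro's lemma, we may delete the factor $k[\chi]$ and replace $H$ by $K\rtimes(A_n\times GL(T))$.

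We have
$$k[K]=\mathrm{Sym}(T\otimes V_n^*)\big/\big(T^{(1)}\otimes\beta_n^*W_n^*\big),\qquad V_n^{*(1)}/\beta_n^*W_n^*=\theta_n.$$
Filtering by powers of the ideal generated by the squares of linear functions gives
$$\operatorname{gr}k[K]=\Lambda^*(T\otimes V_n^*)\otimes\mathrm{Sym}(T^{(1)}\otimes\theta_n).\tag{6.2}$$

*Step 4: the list.* Use the normalized cobar complex of $K$. Its $p$-th term has $p$ extra factors of the augmentation ideal of $k[K]$, each of positive $T$-degree. Only the part of total $T$-degree zero has $GL(T)$-cohomology. In that part, $p$, the degree in $\psi$, and the degree in (6.2) are all at most $\delta$.

Now use (6.2), the splitting $W^*=W_n^*\oplus T^*$, and the filtration of $V_n^*$ by $W_n^*$ and $L^{-1}$. The part of $T$-degree zero acquires a finite filtration with quotients
$$M'\otimes Z\otimes M''.$$
Here $M'$ is an $A_n$-module of some type $(w',d',t')$, and $M''$ is a finite-dimensional $GL(T)$-module.

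We may assume $P$ simple. The constructions are polynomial in $W_n^*$, of degree bounded in terms of $(w,d,t)$. So the types and the modules $M''$ range over finite sets independent of $n$, $D$ and $s$.

For each such quotient, and each $a$ with $H^a(GL(T),M'')\neq0$, put $(\varepsilon;w',d',t')$ in the list, where
$$\varepsilon=(m-1)+p+a.$$
The list is finite by (F4). Assertion 1 follows from the Künneth formula for $A_n\times GL(T)$.

*Step 5: the exponents.* If $w<0$, then $w'\ge w+\nu>w$. This is assertion 3.

Let $w\ge0$, and consider a term of degree $i\le w$ in $y_T$. Then
$$w'\ge w-i+\nu\ge1.$$
Suppose $\varepsilon=0$, so that $m=1$ and $p=0$. If $i=0$, then $w'>w$. If $i>0$, then $\psi$ does not occur in the term, because $\psi$ and $y_T$ are single variables with $\psi y_T=0$. So $\mathcal N_\nu$ is the only source of positive $T$-degree. This forces $\nu\ge2i$, and hence $w'\ge w+i>w$. This proves assertion 2. ∎

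**Theorem 6.2.**

*(a) If $w\ge0$ and $(w,d,t)\ne(0,0,0)$, then $(s;w,d,t)$ is null for every $s$.*

*(b) For every type $(w,d,t)$, the tuple $(s;w,d,t)$ is null for all sufficiently large $s$.*

*Proof.* (a) Suppose $w>s\ge0$ and $2^n>D$. The weights of $M\otimes Z_D$ are at most $D-w2^{n+1}<-s2^n$. So $(s;w,d,t)$ is null by (2.1).

Now induct on $s$, and for fixed $s$ use descending induction on $w$, treating all $d$ and $t$ at once. Every tuple supplied by Proposition 6.1 has $w'\ge1$. It has either smaller $s$, or the same $s$ and larger $w$. So the induction closes.

(b) For $(w,d,t)=(0,0,0)$ and $s>0$, nullity holds because $Z$ has nonnegative weights. The other cases with $w\ge0$ are covered by (a). For $w<0$, use descending induction on $w$ and the finiteness of the list in Proposition 6.1. ∎

## 7. Proof of Theorem D

We first remove $Z$. The weights of $Z_D/k$ lie in $[1,D]$. By Lemma 3.2 with $d=0$, the map
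$$\mathrm{Ext}^{s,u}\otimes k\to H^s(G,L^{-u}\otimes Z_D)\quad\text{is injective if }2^j\mid u\text{ and }j>2s+\log_2D.\tag{7.1}$$

To pass from $A_n$ to $G$, we use
$$R=k[G/A_n]=k[\xi_1^{2^n},\xi_2^{2^{n-1}},\dots,\xi_n^2,\xi_{n+1},\xi_{n+2},\dots],$$
where cosets are normalized by $\xi_0=1$. For every $G$-module $M$ we have $H^*(A_n,M)=H^*(G,R\otimes M)$. The quotient $\bar R=R/k$ has weights at least $2^n$.

### The case $w=1$

The module $\bar R\otimes V_n^*\otimes Z$ has nonnegative weights, so its cohomology is concentrated in degree zero. Hence
$$H^s(G,V_n^*\otimes Z)\cong H^s(A_n,V_n^*\otimes Z)\qquad\text{for }s\ge2.$$
The module $V_n^*$ is filtered by $W_n^*$ and $L^{-1}$, of types $(0,1,0)$ and $(0,0,1)$. By Theorem 6.2(a), for each fixed $s\ge2$ these groups vanish when $D$ is large and $n$ is large in terms of $D$.

Now fix $s\ge3$. The exact sequence
$$0\to L^{-2^n}\to V_n^*\to V_{n-1}^*\to0$$
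shows that $H^s(G,L^{-2^n}\otimes Z_D)=0$ for some $D$ and all large $n$. By (7.1), $\mathrm{Ext}^{s,2^n}=0$ for all large $n$. Thus $\mathcal H_1^s=0$.

### General $w$

The sequences $0\to\bar R^{\otimes p}\to R\otimes\bar R^{\otimes p}\to\bar R^{\otimes(p+1)}\to0$ show that $H^s(G,\theta_n^w\otimes Z)=0$ provided that
$$H^{s-p}(A_n,\bar R^{\otimes p}\otimes\theta_n^w\otimes Z)=0\quad\text{for all }p\ge0.\tag{7.2}$$

As an $A_n$-module, $\bar R$ is the ideal $\mathfrak m$ of the base point of $G/A_n$. Filter $\bar R^{\otimes p}$ by total $\mathfrak m$-adic order. The part of order greater than $2w$ has positive weights after tensoring with $\theta_n^w$. So we need only consider $p\le2w$, and tensor products of symmetric powers of $\mathfrak m/\mathfrak m^2$ of total degree at most $2w$. For the same reason, we may replace $\mathfrak m/\mathfrak m^2$ by its submodule of weights at most $w2^{n+1}$.

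The group $A_n$ stabilizes the line $kq_{n+1}$. So $g\mapsto g(kq_{n+1})$ maps $G/A_n$ equivariantly to the space of complements of $V_n$ in $V_{n+1}$. As an $A_n$-space, the latter is $\mathrm{Hom}(L^{2^{n+1}},V_n)$. Its linear coordinates pull back to the first $n+1$ generators of $R$. These generators therefore span a submodule $V_n^*\otimes\theta_n^{-1}$ of $\mathfrak m/\mathfrak m^2$.

The quotient is filtered by the characters $L^{-1}\otimes\theta_n^{-2^i}$ for $i\ge1$. Only those with $2^i\le w$ are relevant.

Hence, apart from subquotients with positive weights, the modules $\bar R^{\otimes p}\otimes\theta_n^w$ are filtered by modules of finitely many types, independent of $n$. By Theorem 6.2(b), there is an $s_0(w)$ such that, for each $s\ge s_0(w)$, condition (7.2) holds for some $D$ and all large $n$. Then (7.1) gives $\mathrm{Ext}^{s,w2^{n+1}}=0$ for all large $n$. Thus $\mathcal H^s_w=0$. ∎
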